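# Conjugacy of shifts of finite type is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify two-sided shifts of finite type up to topological conjugacy. An isomorphism of ordered dimension modules is induced by a conjugacy exactly when a computable obstruction vanishes. The obstruction takes values in finite quotients of $K_2(\mathbb Z[t]/t^N)$. Consequently, strong shift equivalence over $\mathbb Z_+$ is decidable, and Williams' shift equivalence conjecture holds for full shifts and for all positive matrices.

## 1. Introduction

Every shift of finite type (SFT) is conjugate to the edge shift $X_A$ of a square matrix $A$ over $\mathbb Z_+$. Williams [Wi] proved that $X_A$ and $X_B$ are conjugate exactly when $A$ and $B$ are *strong shift equivalent*, that is, joined by a chain of elementary equivalences $RS\sim SR$ over $\mathbb Z_+$.

This relation has several other descriptions. For essential matrices it is stable isomorphism of Cuntz–Krieger algebras preserving the diagonal and the gauge action [CK, CR]. Matsumoto [Ma] extended that description to $\lambda$-graph systems. It is also graded Morita equivalence of Leavitt path algebras [BD]. None of these descriptions gives a way to decide it.

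**Previous results.** Krieger's *dimension module* is
$$D(X_A)=\operatorname{coker}(I-tA)=\mathbb Z[t]^n/\mathbb Z[t]^n(I-tA),$$
ordered by the image of $\mathbb Z_+[t]^n$. Isomorphism of these ordered modules is *shift equivalence*. Kim and Roush proved that shift equivalence is decidable [KR1] and strictly weaker than conjugacy [KR2, KR3]. Their obstruction comes from sign and gyration numbers [KRW]. Wagoner [Wa] found another using $K_2$ of the dual numbers.

Sufficient conditions for conjugacy were confined to special families, such as certain $2\times2$ matrices [Ba] and certain graphs with disjoint cycles [ADN]. In 2026 Jeandel [J] settled Ashley's $8\times 8$ example and finitely many of Baker's examples by computer. Decidability remained open, as did the case of full shifts and the range of the dimension representation [Bo, BD, J].

**New results.** An irreducible component of period $e$ is a union of $e$ sets cyclically permuted by the shift $\sigma$. Each, with the map $\sigma^e$, is a mixing SFT, possibly a point. We call these the *mixing pieces*. Their dimension modules are the simple ordered subquotients of $D(X)$. An isomorphism $\theta:D(X)\to D(Y)$ of ordered modules therefore matches the pieces and induces an isomorphism $\theta_Z$ for each piece $Z$ of $X$.

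Let $Z$ be an infinite mixing SFT with $o_k$ periodic orbits of length $k$. Only finitely many $o_k$ vanish. Define the finite group
$$\Omega(Z)=\Big(\bigoplus_{k:\,o_k=0}(\mathbb Z/k)\,\epsilon_k\Big)\Big/\Big\langle\ \sum_{j\ge1}2^{j-1}k\,\epsilon_{2^jk}\ :\ o_k\ge2\Big\rangle,$$
where $\epsilon_m=0$ if $o_m>0$. In §3 we define $\omega(\theta_Z)\in\Omega(Z)$, additive under composition.

**Theorem A.** *Let $X,Y$ be SFTs. An isomorphism $\theta:D(X)\to D(Y)$ of ordered modules is induced by a topological conjugacy if and only if $\omega(\theta_Z)=0$ for every infinite mixing piece $Z$ of $X$.*

**Theorem B.** *There is an algorithm that decides, given square matrices $A,B$ over $\mathbb Z_+$, whether $X_A$ and $X_B$ are topologically conjugate.*

The two algebraic relations above are therefore decidable too. Theorem A has the following immediate consequences.

1. If a mixing SFT has orbits of every length $k\ge2$, then every SFT shift equivalent to it is conjugate to it. This covers full shifts (the Little Shift Equivalence Conjecture), positive matrices, and primitive $2\times2$ matrices, including all of Baker's examples.
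2. For an infinite mixing SFT, the range of the dimension representation is the kernel of $\omega$ on the order automorphisms of $D(X)$.
3. Each shift equivalence class contains finitely many conjugacy classes, and only one if the entropy is zero.

**Method and credits.** We use polynomial matrices and elementary operations, as in [BW], but allow small negative coefficients and interpret them as forbidden words. The conjugacy class then becomes locally constant on elementary equivalence classes, in the topology of Harbater's ring of convergent integer power series. Deep congruence subgroups over this ring are nearly dense in contractible real groups. This reduces the problem to a computation modulo a power of $t$.

The argument is inspired by the Kim–Roush path method (see [BKR]). The removal of loops in §4 follows [BBG]. Reducing the general problem to the mixing case and the dimension representation is an idea of Kim and Roush [KR4], and we prove the form we need. For standard symbolic dynamics we refer to [LM].

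## 2. Graphs with forbidden words

A *graph* is a finite directed graph whose edges have positive integer lengths. We identify it with its matrix $P$ over $t\mathbb Z_+[t]$. For a set $F$ of nonempty paths, called *words*, the matrix $F(t)$ counts them by endpoints and length. Inequalities between series are coefficientwise.

A *timed path* assigns an integer time to each visit to a vertex, increasing along each edge by its length. For finite $F$, let $X(P,F)$ be the SFT of bi-infinite timed paths containing no word of $F$. Thus $X_A=X(tA,\emptyset)$.

A *future* is a right-infinite timed path containing no word of $F$. In Krieger's construction, $D(X(P,F))$ is generated by the compact open sets of futures, additively under disjoint union. Two sets are identified if a homeomorphism between them changes paths only before a fixed time, and $t$ acts by time translation. A conjugacy is a local rule, so it acts on futures up to initial segments and induces an isomorphism of these modules.

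The *marking* $\mathbb Z[t]^n\to D(X(P,F))$ sends the $i$th basis vector to the class of the futures starting at vertex $i$ at time $0$. When $F=\emptyset$ it identifies $D$ with $\operatorname{coker}(I-P)$.

Call $F$ *nonoverlapping* if two distinct occurrences of its words in a path never share an edge position. Put $M(P,F)=I-P+F(t)$, and write $e_{ij}(a)$ for an elementary matrix.

**Lemma 2.1.**

(a) *(Swap.) If $F\cup F'$ is nonoverlapping and $F(t)=F'(t)$, there is a marking-preserving conjugacy $X(P,F)\to X(P,F')$.*

(b) *(Move.) Let $F$ be nonoverlapping, and let $e:i\to j$, $i\ne j$, be an edge of length $k$ occurring in no word of $F$. Form $P'$ by replacing $e$ with composite edges $[eg]$, one for each edge $g$ leaving $j$. Form $F'$ by adding to $F$ the word $[eg_1]g_2\cdots g_m$ for each $g_1\cdots g_m\in F$ starting at $j$. Then*
$$M(P',F')=e_{ij}(t^k)M(P,F),\qquad F'(t)=e_{ij}(t^k)F(t),$$
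*and there is a marking-preserving conjugacy $X(P,F)\to X(P',F')$.*

*The dual move joins $e$ to the preceding edge. It multiplies both matrices on the right by $e_{ij}(t^k)$ and acts on markings by $x\mapsto xe_{ij}(t^k)$.*

*Proof.* (a) Pair the words of $F\setminus F'$ with those of $F'\setminus F$, preserving endpoints and lengths, and replace every occurrence by its partner. An additional occurrence created in this way would overlap an inserted word. So none is created, and the rule is an involution exchanging the two subshifts and their sets of futures.

(b) Join each occurrence of $e$ to the next edge. Occurrences of $F$ correspond to occurrences of $F'$, and futures from each vertex correspond bijectively. In the dual move, the futures from $i$ that begin with $e$ become the futures from $j$ at time $k$. The matrix identities follow by counting. ∎

## 3. The obstruction

### 3.1. Facts about $K_2$

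Rings are commutative until §9. The Steinberg group $\mathrm{St}_n(R)$ has generators $x_{ij}(a)$ mapping to $e_{ij}(a)$. The kernel of the stable map $\mathrm{St}(R)\to E(R)$ is the central subgroup $K_2(R)$. We use the notation $w_{ij}$, $h_{ij}$, $\{u,v\}$ of [Mi]. If $u=1-ab$ is a unit, the Dennis–Stein symbol is
$$\langle a,b\rangle=x_{21}(-b/u)\,x_{12}(-a)\,x_{21}(b)\,x_{12}(a/u)\,h_{12}(u)^{-1}.\tag{1}$$
Put $T_N=\mathbb Z[t]/(t^N)$. We use four known facts.

- **(K1)** One has $\langle a,b\rangle=\langle b,a\rangle^{-1}$, $\ \langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle$ and $\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle$. If $a$ is a unit, $\langle a,b\rangle=\{a,1-ab\}$. For a nilpotent ideal $J$, the kernel of $K_2(R)\to K_2(R/J)$ is generated by the $\langle a,b\rangle$ with $a\in J$ [We, III.5.11].
- **(K2)** $\mathrm{SL}_n(\mathbb Z[t])=E_n(\mathbb Z[t])$ for $n\ge3$ [Su], and $K_2(\mathbb Z[t])=K_2(\mathbb Z)$ is generated by $\{-1,-1\}$ [We].
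- **(K3)** For $n\ge5$, the kernel of $\mathrm{St}_n(R)\to E_n(R)$ is central [vdK2], and $\mathrm{St}_n(T_N)\to\mathrm{St}(T_N)$ is injective [vdK1].
- **(K4)** The kernel of $K_2(T_N)\to K_2(\mathbb Z)$ has order $N!$ (Geller–Roberts; see [AGH, Theorem A]).

Define $\mathrm{rot}_k=\langle t^{k-1},t\rangle$ and $\mathrm{sw}_k=\{-1,1-t^k\}$. They will represent rotating an orbit of length $k$ and swapping two such orbits.

**Lemma 3.1.** *The group $K_2(T_N)$ is the direct product of $K_2(\mathbb Z)$ and cyclic groups of order $k$ generated by $\mathrm{rot}_k$, $2\le k\le N$. Moreover,*
$$\langle t^a,t^b\rangle=\mathrm{rot}_{a+b}^{\,b},\qquad \mathrm{sw}_k=\prod_{j\ge1}\mathrm{rot}_{2^jk}^{\,2^{j-1}k}.$$

*Proof.* The first formula follows from (K1) by induction on $b$. Taking $a=0$ gives $\mathrm{rot}_k^k=1$.

In $T_{N+1}$, let $\varepsilon\in\mathbb Zt^N$. Then $\langle\varepsilon,tc\rangle=\langle\varepsilon c,t\rangle$ is a power of $\mathrm{rot}_{N+1}$. Modulo these powers, $\langle\varepsilon,b\rangle$ depends only on $b(0)$, depends on it additively, and is trivial for $b=1$. So $\mathrm{rot}_{N+1}$ generates the kernel of $K_2(T_{N+1})\to K_2(T_N)$. Induction and (K4) give the decomposition.

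For $s=t^k$ we have $\mathrm{rot}_{2k}^k=\langle s,s\rangle=\langle s,1\rangle\langle s,-1\rangle=\{-1,1+s\}$. Hence $\mathrm{sw}_k=\mathrm{rot}_{2k}^k\,\mathrm{sw}_{2k}$. Iterate. ∎

Fix an infinite mixing SFT with reciprocal zeta function $p=\prod_k(1-t^k)^{o_k}$. Choose $N\ge1$ with $o_k>0$ for all $k>N$. For $L\ge N$, let $\Pi_L\subset K_2(T_L)$ be generated by $K_2(\mathbb Z)$, the $\mathrm{rot}_k$ with $o_k\ge1$, and the $\mathrm{sw}_k$ with $o_k\ge2$. By Lemma 3.1, reduction gives
$$K_2(T_L)/\Pi_L\cong K_2(T_N)/\Pi_N\cong\Omega.\tag{2}$$

### 3.2. Equivalences

An *equivalence* $g:M\to M'$ over $R$ is a pair $(U,V)\in\mathrm{St}_n(R)^2$ whose matrices satisfy $M'=UMV^{-1}$. We write $M'=gM$. It induces the map $x\mapsto xV^{-1}$ on cokernels. It is a *loop* if $M'=M$.

In this section we freely replace $M$ by $M\oplus I$ and call the added indices *spare*. A *relabelling* is an equivalence $(w,w)$, where $w\in\mathrm{St}(\mathbb Z)$ lifts an even permutation matrix. We make odd permutations even by also exchanging two spare indices.

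For each ordering of the indices, the unitriangular groups lift canonically to the Steinberg group. An equivalence is *triangular* if, for some ordering, $U$ is the lift of a lower and $V$ of an upper unitriangular matrix. Gaussian elimination is triangular.

The group $\mathrm{GL}(R)$ acts on $\mathrm{St}(R)$ by the unique automorphisms lifting conjugation. A block diagonal matrix acts on the generators of an off-diagonal block as it does on the corresponding matrices. For invertible $M$ put
$$\delta(g)=U\cdot{}^{M}(V^{-1})\in\mathrm{St}(R).$$
This lifts $M'M^{-1}$, which gives $\delta(g'g)=\delta(g')\delta(g)$. For a loop, $\delta(g)$ lies in $K_2(R)$ and is unchanged when $g$ is conjugated by an equivalence.

**Lemma 3.2.**

(a) *Exchanging two equal entries $u$ of a diagonal matrix has $\delta=\{-1,u\}$.*

(b) *Let $u=1-xy$ be a unit. Let $g_1,g_2$ be the Gaussian eliminations of $\begin{pmatrix}1&-x\\-y&1\end{pmatrix}$ to $\operatorname{diag}(1,u)$ and $\operatorname{diag}(u,1)$. Let $\pi$ exchange the entries of $\operatorname{diag}(1,u)$. Then $\delta(g_2)=\langle x,y\rangle\,\delta(\pi g_1)$.*

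*Proof.* Up to operations on spare indices, a transposition lifts to $w_{12}(1)h_{1m}(-1)$ with $m$ spare. On $\operatorname{diag}(u_1,u_2,\dots)$ it therefore has
$$\delta=\{-1,u_1\}\,w_{12}(1)w_{12}(-u_1/u_2)=\{-1,u_1\}\,h_{12}(u_1/u_2)^{-1}.$$
This proves (a) and gives $\delta(\pi)=\{-1,u\}h_{12}(u)$.

Next, $\delta(g_1)=x_{12}(x/u)x_{21}(y)$ and $\delta(g_2)=x_{21}(y/u)x_{12}(x)$. By (1) and (K1),
$$\delta(g_2)\delta(g_1)^{-1}=\langle-x,-y\rangle h_{12}(u)=\langle x,y\rangle\{-1,u\}h_{12}(u).\qquad∎$$

### 3.3. Definition of $\omega$

A *presentation* is a matrix $M=I-A$ of determinant $p$, with $A$ over $\mathbb Z_+[[t]]$ and $A(0)$ nilpotent. We view $A$ as a graph, here allowing infinitely many edges and edges of length zero. It is *separated* if each vertex is the base point of at most one primitive closed path of length at most $2N$.

Order the vertices of a separated presentation and apply Gaussian elimination. The $i$th diagonal entry is $1$ minus the series of first returns to $i$ through earlier vertices. Modulo $t^N$ it is $1$ or $1-t^k$. Since the determinant is $p$, each $1-t^k$ with $k<N$ occurs $o_k$ times. Sorting the entries by a relabelling gives an equivalence $\tau_M:M\to\Delta$ over $T_N$, where $\Delta$ depends only on $p$.

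**Lemma 3.3.** *Modulo $\Pi_N$, the element $\delta(\tau_M)$ is independent of all choices.*

*Proof.* Two sortings differ by transpositions of equal entries, which Lemma 3.2(a) handles. It remains to interchange adjacent vertices $i,j$ in the ordering.

Both eliminations consist of the same triangular equivalence, which clears everything outside a block
$$\begin{pmatrix}1-a&-x\\-y&1-b\end{pmatrix}$$
on $\{i,j\}$, followed by one of the two eliminations of this block. Here $a,b,x,y$ count paths whose interior vertices precede $i$ and $j$.

If $y=0$ in $T_N$, both eliminations of the block have $\delta=x_{ij}(x/(1-b))$. The case $x=0$ is symmetric. Otherwise separatedness forces $a=b=0$, $x=t^k$ and $y=t^l$ in $T_N$, with $o_{k+l}\ge1$. By Lemma 3.2(b), the discrepancy is $\langle t^k,t^l\rangle\in\Pi_N$. ∎

For an equivalence $g:M\to M'$ of separated presentations, define
$$\omega(g)=\big[\delta(\tau_{M'}\,g\,\tau_M^{-1})\big]\in\Omega.$$
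This is additive. It vanishes on relabellings and on triangular equivalences, because for these we may take $\tau_M=\tau_{M'}g$. For a loop it is the class of $\delta(g)$.

**Lemma 3.4.** *Let $M,M'$ be polynomial presentations.*

(a) *Every module isomorphism $\theta:\operatorname{coker}M\to\operatorname{coker}M'$ is induced by an equivalence over $\mathbb Z[t]$.*

(b) *If a loop over $\mathbb Z[t]$ induces the identity, then its $\delta$ lies in $K_2(\mathbb Z)\subset K_2(T_L)$ for every $L$.*

*Proof.* (a) This is Fitting's argument. Let matrices $R,S$ lift $\theta,\theta^{-1}$, and put
$$(x,y)V^{-1}=(x-yS,\ y+(x-yS)R).$$
This map carries the row space of $M\oplus I$ onto that of $I\oplus M'$ and induces $\theta$. So $I\oplus M'=U(M\oplus I)V^{-1}$ with $\det U=\det V=1$. Apply (K2) and relabel.

(b) The matrices of the loop are $V=I+WM$ and $U=I+MW$ for some polynomial matrix $W$. In block notation, the following loops at $M\oplus I$ have $\delta=1$:
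$$(x_{12}(MZ),x_{12}(Z)),\qquad(x_{21}(Z),x_{21}(ZM)),\qquad(I\oplus V,I\oplus V).$$
We have
$$e_{21}(-WU^{-1})\,e_{12}(M)\,e_{21}(W)\,e_{12}(-MV^{-1})=U\oplus V^{-1}.$$
So a product of these loops has the same matrices as the given loop. The two differ by an element of $K_2(\mathbb Z[t])^2=K_2(\mathbb Z)^2$. ∎

For separated polynomial presentations we can thus define $\omega(\theta)=\omega(g)$, for any polynomial $g$ inducing $\theta$.

Let $A^{[m]}$ be the higher block graph whose vertices are the paths of length $m$. By the Fine–Wilf theorem, $I-tA^{[m]}$ is separated for $m\ge4N$. If $I-tA$ is separated, so are all its higher block presentations.

**Proposition 3.5.** *If $\theta$ is induced by a conjugacy between separated edge shifts, then $\omega(\theta)=0$.*

*Proof.* By Williams' decomposition theorem, the conjugacy is a composite of elementary conjugacies and their inverses. An elementary conjugacy for $A=RS$, $B=SR$ is described by a bipartite graph, and it induces $R$ up to a power of $t$. The $2m$-block graph of that bipartite graph describes the same conjugacy between $A^{[m]}$ and $B^{[m]}$, up to a shift. So we may assume that every edge shift in the chain is separated.

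Then $\begin{pmatrix}I&-tR\\-S&I\end{pmatrix}$ is separated. Its two block eliminations are triangular equivalences to $(I-tA)\oplus I$ and $I\oplus(I-tB)$. Together they induce $tR$, so $\omega(tR)=0$. Taking $R=I$ gives $\omega(t)=0$. ∎

Thus $\omega(\theta)$ is defined for every module isomorphism between dimension modules of infinite mixing SFTs, independently of the separated edge shifts chosen. Since a conjugacy restricts to the mixing pieces, **necessity in Theorem A follows.**

## 4. Preparing two mixing shifts

In §§4–7, $X$ and $Y$ are infinite mixing SFTs and $\theta:D(X)\to D(Y)$ is an isomorphism of ordered modules. Let $\rho<1$ be the smallest positive zero of $p$.

For $0<r<1$, let $\mathbb R_r$ be the Banach algebra of real power series with $\|y\|=\sum|y_k|r^k<\infty$. Let $\mathbb Z_r$ be its closed subring of integer series. For matrices we use the maximum row sum of the norms of the entries. Integrality gives
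$$y\in\mathbb Z_r,\ \|y\|\le r^{2m}\quad\Longrightarrow\quad y=t^my'\ \text{ with }y'\in\mathbb Z_r,\ \|y'\|\le r^m.\tag{3}$$

Consider matrices $K=I-C$ with $C\ge0$ over $t\mathbb Z_r$. A *positive step* between two such matrices is left or right multiplication by $x_{ij}(y)$ with $0\le y\in t\mathbb Z_r$. A *positive chain* is a composite of positive steps, their inverses, and relabellings.

If $\det K$ has no zero on $[0,r]$, Perron–Frobenius theory shows that $C(r)$ has spectral radius below $1$. Then $K^{-1}=\sum C^m$ is nonnegative with entries in $\mathbb Z_r$, and Gaussian elimination of $K$ is a positive chain.

**Proposition 4.1.** *There are $r\in(\rho,1)$, a polynomial $q$, and, for all large $n$, separated irreducible graph presentations $M_X,M_Y$ of $X,Y$ on the vertices $0,\dots,n-1$, with the following properties.*

(a) *In $|z|\le r$, the polynomial $q$ has no zero and $p$ has only the simple zero $\rho$. Both matrices have the form*
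$$\begin{pmatrix}1-d&-v\\-u&K\end{pmatrix},\qquad\det K=q,$$
*with all entries of $u,v$ nonzero. In particular they have the same first-return series $f=d+vK^{-1}u=1-p/q$ at the vertex $0$, called the hub.*

(b) *Both entries $d$ dominate a common polynomial $\varphi=f_0+t^a+t^b$, where $f_0\ge0$, $f_0(r)>1$, and the exponents of $f_0$ have gcd $1$.*

(c) *There is a positive chain $K_X\to K_Y$ which has $\omega=0$ as an equivalence $(1-f)\oplus K_X\to(1-f)\oplus K_Y$.*

(d) *Each $\mathrm{rot}_k$ with $o_k\ge1$, and each $\mathrm{sw}_k$ with $o_k\ge2$, is $\delta$ of a closed positive chain at $K_X$.*

*The presentations arise from separated edge shifts by moves and inverse moves through separated graphs, so they can be used to compute $\omega(\theta)$.*

*Proof.* Moves and Gaussian elimination preserve separatedness, since they only remove visits of orbits to vertices. So does inserting a vertex that has a single incoming edge.

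*Step 1: a common first-return series.* We use Ashley's theorem [As] on mixing SFTs of equal entropy. Suppose $D(Y)$ is a quotient of $D(X)$, and the period of each periodic point of $X$ is divisible by the period of one in $Y$. Then there is a right-closing factor map $X\to Y$ that is one-to-one almost everywhere. These hypotheses hold here.

Recode this map as a one-block map of one-step SFTs with a magic symbol having exactly one preimage [LM, §9.1]. It has no diamonds, so each word beginning and ending with that symbol has exactly one preimage. Take a long such word and its preimage as hubs in the higher block graphs. Closed paths at the two hubs correspond bijectively, so the hubs have the same first-return series $f_1$. If the word is long enough, both graphs are separated and have a cycle avoiding the hub. In particular $f_1$ is not a polynomial.

Both non-hub blocks have determinant $q_1=p/(1-f_1)$, whose zeros have modulus greater than $\rho$. Choose $r_1\in(\rho,1)$ below all these moduli. Then $1<f_1(r_1)<\infty$.

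Use moves to isolate and discard non-hub vertices without a self-loop, until none remain. With $K=I-C$, we can then *push* by moves:
$$(d,v)\mapsto(d+vu,\,vC)\qquad\text{or}\qquad(d,u)\mapsto(d+vu,\,Cu).$$
Pushing preserves $K$ and irreducibility. Repeated pushing makes all entries of $u,v$ nonzero and divisible by a high power of $t$, and makes $d$ converge coefficientwise to the first-return series.

*Step 2: a new hub.* Choose a truncation $e_1$ of $f_1$ with $e_1(r_1)>1$ and exponents of gcd $1$. For large $m$, the one-vertex graph $e_1$ has at least two orbits of every length greater than $m$. Let $e$ be the truncation of $f_1$ at such a degree $m$, with $e\ge e_1$ and $e\ne e_1$.

Push until $d\ge e$ and $t^2\mid v$. Insert a new vertex, entered from the old hub by one edge of length $1$. Transfer to it all edges leaving the old hub except the self-loops $e$, shortening each by $1$. Make the new vertex the hub.

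The new non-hub block is block triangular, with diagonal blocks $1-e$ and the old $K$. Its determinant is $q=q_1(1-e)$ for both shifts. It contains all orbits of length at most $m$, and hence at least $\min(o_k,2)$ orbits of each length $k$.

Choose $r$ as in (a). The series $f=(f_1-e)/(1-e)$ is infinite, has exponents of gcd $1$, and has $f(r)>1$. So we can choose $\varphi\le f$ as in (b). Push again to obtain (a) and (b), with many hub loops besides $\varphi$. Subdividing such a loop replaces $K$ by $K\oplus1$. This gives any large size $n$ and as many spare indices in $K$ as we need.

*Step 3: comparing the non-hub blocks.* Let $c=c'+c''$ with $c',c''\ge0$, $t^2\mid c''$ and $c(r)<1$. The two eliminations of $\begin{pmatrix}1-c'&-t\\-c''/t&1\end{pmatrix}$ give a positive chain
$$(1-c)\oplus1\ \longleftrightarrow\ (1-c')\oplus\Big(1-\frac{c''}{1-c'}\Big).\tag{4}$$
If the presentation containing the left side is separated, so are the other two, and the chain has $\omega=0$.

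Diagonalize $K_X$ and $K_Y$. Each has an entry $1-e$, and further entries $1-c_i$ with product $q_1$ and $c_i(r_1)<1$. Use (4) to split $1-e$ into $1-e_1$ and $1-h$, where $h=(e-e_1)/(1-e_1)$. Note that $t^2\mid h$. Let $s<r_1$ satisfy $e_1(s)=1$. By the renewal theorem, $h_ks^k$ tends to a positive limit.

Apply (4) repeatedly to each $c_i$, taking for $c'$ a single monomial of lowest degree. Separatedness ensures $t^2\mid c''$. Write $1-c_i=\prod_k(1-t^k)^{a_{ik}}$, where the $a_{ik}\ge0$ count orbits. For any $l$, finitely many steps split off all factors with $k<l$ and leave
$$1-c_i^{(l)}=\prod_{k\ge l}(1-t^k)^{a_{ik}}.$$
Since $\sum_ka_{ik}r_1^k<\infty$, we have $c_i^{(l)}(s)\to0$ as $l\to\infty$. The multiset of entries $1-t^k$ split off is determined by $q_1$, so it is the same for $X$ and $Y$.

Now absorb these remainders into $1-h$, one at a time. To absorb $1-c$, use (4) backwards with $c'=c$ and $c''=h(1-c)$. This replaces $h$ by $c+h(1-c)$. The number of nonzero remainders is bounded independently of $l$. So all the series $c''$ and all the new series $h$ agree with the original $h$ modulo $t^l$, and tend to it in the norm $\sup_k|y_k|s^k$. For large $l>2N$ they are therefore nonnegative, and separatedness is preserved.

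The two final diagonal matrices have the same entries apart from the modified entry $1-h^*$. That entry also agrees, because both determinants are $q$. A relabelling completes (c).

*Step 4: closed chains.* Fix $l$. For all large $k$, the coefficient of $t^k$ in $h^*$ is at least $2$, so two applications of (4) split off two entries $1-t^k$. For each of the finitely many remaining $k$, we obtain at least $\min(o_k,2)$ such entries by splitting off all orbits of length at most $k$. Thus a number of spare indices independent of $k$ suffices.

Exchanging two entries $1-t^k$ gives $\mathrm{sw}_k$. For $k\ge2$, Lemma 3.2(b) with $x=t^{k-1}$ and $y=t$ gives a closed positive chain with $\delta=\mathrm{rot}_k$. Also $\mathrm{rot}_1=1$. Conjugating back to $K_X$ proves (d). ∎

Fix these data, with $n\ge6$ so large that $\theta$ is induced by an equivalence $M_X\to M_Y$ in $\mathrm{St}_n(\mathbb Z[t])^2$. This is possible by Lemma 3.4(a), since additional subdivision vertices can be turned into spare indices by moves. From now on $n$ does not change.

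## 5. Signed matrices and realized equivalences

### 5.1. Models

View $\varphi$ as a set $\Lambda$ of hub loops counted by $f_0$, together with two further loops $a_0,b_0$. A *frame* $\Phi$ consists of these loops and of edges $a_i:i\to0$ and $b_i:0\to i$ for each $i\neq0$. We also write $\Phi$ for its matrix.

The *frame words* are the paths $a_iwb_j$ with $w\in\Lambda^*$. They are nonoverlapping, because an $a$-edge occurs only first and a $b$-edge only last. Let $W_\Phi(t)$ count them.

By Proposition 4.1(b) and the renewal theorem, the $k$th coefficient of each entry of $W_\Phi$ exceeds $r^{-k}$ for large $k$. Integer series of small norm have no terms of low degree. We can therefore choose $0<\varepsilon_\Phi\le\varepsilon_0<1$, with $\varepsilon_0$ independent of $\Phi$, such that for $y\in\mathbb Z_+[t]$,
$$\|y\|<4\varepsilon_0\Rightarrow y\le(W_\Phi)_{00},\qquad\|y\|<4\varepsilon_\Phi\Rightarrow y\le(W_\Phi)_{ij}\ \text{ for all }i,j.\tag{5}$$

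Write $B^-$ for the coefficientwise negative part of $B$. Let $O_\Phi$ be the set of matrices $I-A$, with $A$ over $t\mathbb Z_r$, such that
$$\|(A-\Phi)^-_{00}\|<\varepsilon_0,\qquad\|(A-\Phi)^-_{ij}\|<\varepsilon_\Phi\quad\text{for }(i,j)\ne(0,0).$$
This is open in $M_n(\mathbb Z_r)$.

A *model* of a polynomial matrix $M\in O_\Phi$ is a pair $(P,F)$ with $M(P,F)=M$, where $P$ contains $\Phi$ and $F$ is a finite set of frame words. Models exist by (5). For a marked SFT and a polynomial equivalence $g=(U,V)$, let $g_*$ precompose the marking with $x\mapsto xV$.

**Lemma 5.1.** *Let $M=I-A\in O_\Phi$ be polynomial.*

(a) *All models of $M$ have the same marked conjugacy class $[M]_\Phi$.*

(b) *If also $M\in O_{\Phi'}$, and the edges $a_i,b_i$ ($i\neq0$) of each frame occur as terms of $A$, then $[M]_\Phi=[M]_{\Phi'}$.*

(c) *Let $g=(x_{ij}(t^k),1)$ and $gM\in O_\Phi$. If $j\ne0$ or $r^k<\varepsilon_\Phi$, then $[gM]_\Phi=g_*[M]_\Phi$. The transposed statement holds for column operations.*

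*Proof.* (a) Suppose an edge of $P$ outside $\Phi$ has the same endpoints and length as a word of $F$. Swap that word for the edge, and delete the now forbidden edge. Repeating, we reach a *minimal* model, with $F(t)=(A-\Phi)^-$. Two minimal models differ by a swap.

(b) Minimal models for the two frames have the same $P$ and the same $F(t)$. The union of the two families of frame words is nonoverlapping. Apply a swap.

(c) Write $gM=I-A'$, and put $F(t)=(A-\Phi-t^kE_{ij})^-$, with $E_{ij}$ the matrix unit. This differs from $(A-\Phi)^-$ in at most one coefficient, where it agrees with $(A'-\Phi)^-$. So its hub entry has norm below $\varepsilon_0$, and its other entries have norm below $2\varepsilon_\Phi$. By (5) it comes from a model of $M$ that has an edge $e:i\to j$ of length $k$ outside the frame.

Apply the move of Lemma 2.1(b) to $e$. The hypothesis ensures that $F'(t)=e_{ij}(t^k)F(t)$ has hub entry of norm below $4\varepsilon_0$ and other entries of norm below $4\varepsilon_\Phi$. So $F'(t)\le W_\Phi$. The new words have the form $[ea_j]wb_l$, and together with all frame words they are still nonoverlapping. Swap $F'$ for a set of frame words. The result is a model of $gM$. ∎

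Splitting parameters into signed monomials gives the following consequence.

**(S)** *For $M\in O_\Phi$ and $\ell\ge1$ there is $\eta>0$ such that $[gM']_\Phi=g_*[M']_\Phi$ whenever $M'$ is polynomial, $\|M'-M\|<\eta$, and both components of $g$ are products of at most $\ell$ generators with polynomial parameters of norm below $\eta$.*

### 5.2. Passing to limits

We need a standard fact, due to Tits and Vaserstein for elementary groups.

**Lemma 5.2.** *For an ideal $J\subset R$ and $n\ge3$, the kernel of $\mathrm{St}_n(R)\to\mathrm{St}_n(R/J^2)$ lies in the subgroup generated by the $x_{ij}(a)$ with $a\in J$.*

*Proof.* The kernel is the normal closure of the $x_{ij}(a)$ with $a\in J^2$. Let $\Gamma$ be generated by the elements $z={}^{x_{ji}(c)}x_{ij}(a)$ with $a\in J^2$ and $c\in R$. The relation $x_{ij}(a'a'')=[x_{im}(a'),x_{mj}(a'')]$, for a third index $m$, shows that $\Gamma$ lies in the stated subgroup. It remains to show that $\Gamma$ is normal.

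Conjugation by $x_{ji}(b)$ visibly keeps $z$ in $\Gamma$. If $\{k,l\}\ne\{i,j\}$, then $[x_{kl}(b),z]$ is a product of generators with parameters in $J^2$, since the matrix of $z$ is $I$ modulo $J^2$. Finally, writing $x_{ij}(a)=[x_{im}(a),x_{mj}(1)]$ gives
$${}^{x_{ij}(b)}z=[x_{im}(a_1)x_{jm}(a_2),\ x_{mi}(c_1)x_{mj}(c_2)],\qquad a_1,a_2\in J^2.$$
This lies in $\Gamma$ by the preceding case. ∎

Call $M=I-A$, with $A$ over $t\mathbb Z_r$, *good* if:

- $A_{ij}\ge0$ for $(i,j)\ne(0,0)$;
- $A_{i0}$ and $A_{0i}$ are nonzero for all $i\ne0$;
- $\|(A_{00}-\varphi)^-\|<\varepsilon_0$.

A *frame of $M$* is obtained by choosing one term from each of these entries $A_{i0}$ and $A_{0i}$. For such a frame, $M\in O_\Phi$. If polynomial matrices $M_m$ converge to $M$, then $[M_m]_\Phi$ is defined for large $m$. By Lemma 5.1(b), any two frames of $M$ eventually give the same class $[M_m]$.

Let $\mathcal R$ be the ring of sequences of integer polynomials that converge in $\mathbb Z_r$. The limit map $\mathcal R\to\mathbb Z_r$ is onto.

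**Definition.** An equivalence $g:M\to M'$ over $\mathbb Z_r$ between good matrices is *realized* if, for all lifts $(M_m)\in M_n(\mathcal R)$ of $M$ and $(g_m)\in\mathrm{St}_n(\mathcal R)^2$ of $g$,
$$[g_mM_m]=(g_m)_*[M_m]\quad\text{for all large }m.$$

Composites and inverses of realized equivalences are realized. Moreover, **it suffices to check one lift of $g$.** Indeed, the ideal $J$ of null sequences satisfies $J=J^2$ by (3). By Lemma 5.2, two lifts differ by a fixed finite product of generators whose parameters tend to zero, and (S) applies.

**Lemma 5.3.**

(a) *For good $M$ and $\ell\ge1$ there is $\eta>0$ such that a loop at $M$ is realized whenever both its components are products of at most $\ell$ generators with parameters of norm below $\eta$.*

(b) *Let $y\ge0$ be a row vector over $t\mathbb Z_r$ with $y_0=y_i=0$, and let $g=(\prod_{j\ne i}x_{ij}(y_j),1)$. If $M$ and $gM$ are good and have a common frame, then $g$ is realized. The same holds for columns.*

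*Proof.* (a) Lift the parameters by truncation and apply (S).

(b) Write $M=I-A$ and $gM=I-A'$, and let $\Phi$ be the common frame. Apply the monomials of $y$ in order of increasing degree. After a partial sum $y'$ ending in degree $k$, row $i$ of $A$ has become $A_i-y'+y'A$. In degrees at most $k$ this dominates row $i$ of $A'$. In higher degrees it dominates row $i$ of $A$. The hub entry never decreases.

So all intermediate matrices lie in $O_\Phi$, and they converge to $gM$. Stop when the remaining tail of $y$ is small enough for (S) at $gM$. For large $m$, Lemma 5.1(c) handles the finitely many monomials applied to $M_m$, and (S) handles the truncated tail. ∎

Let $K=I-C$ with $C\ge0$ over $t\mathbb Z_r$ and $\det K=q$. Put
$$M(K,u,v)=\begin{pmatrix}1-f+vK^{-1}u&-v\\-u&K\end{pmatrix}=\begin{pmatrix}1&-vK^{-1}\\0&I\end{pmatrix}\begin{pmatrix}1-f&0\\0&K\end{pmatrix}\begin{pmatrix}1&0\\-K^{-1}u&I\end{pmatrix}.\tag{6}$$
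Call $(u,v)$ *admissible* for $K$ if this matrix is good. All sufficiently small nonnegative $u,v$ with nonzero entries are admissible, since $f\ge\varphi$. Let $c_{K,u,v}:(1-f)\oplus K\to M(K,u,v)$ be the triangular equivalence displayed in (6).

**Proposition 5.4.** *For every positive chain $\gamma:K\to K'$ and all admissible pairs, the equivalence $c_{K',u',v'}\,\gamma\,c_{K,u,v}^{-1}$ is realized.*

*Proof.* First let $\gamma=1$. If $v\le v'$, the equivalence $M(K,u,v')\to M(K,u,v)$ is realized by Lemma 5.3(b), with $i=0$ and $y=(0,(v'-v)K^{-1})$. Changes of $u$ are symmetric. So the claim holds for comparable admissible pairs. Given any two admissible pairs, choose an admissible $(u'',v'')$ so small that adding it to either preserves admissibility. Each pair is then linked to $(u'',v'')$ through this sum.

It now suffices to treat one step, with any convenient admissible pairs. For $K'=e_{ij}(y)K$, take $u'=e_{ij}(y)u$ and $v'=v$. By the Steinberg relations, the equivalence in question is $(x_{ij}(y),1)$, which Lemma 5.3(b) realizes. Column steps are symmetric. A relabelling, with $u,v$ permuted accordingly, just renames the vertices of models. ∎

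## 6. Congruence loops are realized

Let $M=M_X$, and let $\zeta$ be a positive column vector spanning the kernel of $M(\rho)$. For a loop $(U,V)$ at $M$ over $\mathbb Z_r$, the vector $V(\rho)\zeta$ is a nonzero multiple of $\zeta$. Call the loop *oriented* if this multiple is positive.

**Proposition 6.1.** *For all large $L$, every oriented loop at $M$ that is trivial in $\mathrm{St}_n(T_{2L})^2$ is realized.*

*Proof.* All implied constants depend on $M$ and $r$, but not on $L$.

*Small lifts.* A matrix in $\mathrm{SL}_n(\mathbb Z_r)$ near $I$ is a product of a bounded number of elementary matrices with small parameters. Indeed, Gaussian elimination reduces this to matrices $\operatorname{diag}(u,u^{-1})$ with $u$ near $1$. By (3), $u=1-ab$ with $a,b$ small, and (1) gives the factorization.

Choose such a lift $\hat Z\in\mathrm{St}_n(\mathbb Z_r)$ for each $Z$ in a small neighbourhood $\mathcal U$ of $I$, with $\widehat{e_{ij}(y)}=x_{ij}(y)$. Let $\Xi$ be generated by the elements $\hat Z\hat Z'(\widehat{ZZ'})^{-1}$ with $Z,Z',ZZ'\in\mathcal U$. It is central by (K3). By Lemma 5.3(a), we can take $\mathcal U$ so small that all loops in $\Xi^2$, and all loops at $M$ of the form $(\hat U,\hat V)$, are realized.

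*Two real groups.* Put
$$G=\{V\in\mathrm{SL}_n(\mathbb R_r):V\equiv I\bmod t^L\},\qquad H=\{V\in G:V(\rho)\zeta\in\mathbb R_{>0}\zeta\}.$$
The homotopy $V(t)\mapsto V(st)$, $0\le s\le1$, contracts $G$ and does not increase $\|V-I\|$. By evaluation at $\rho$, the group $G$ acts transitively on the sphere of rays in $\mathbb R^n$. Products of matrices $e_{ij}(at^L)$ give local sections. Thus $G\to S^{n-1}$ is a fibre bundle with fibre $H$. Since $S^{n-1}$ is simply connected, $H$ is path connected.

By (6), $M=P\operatorname{diag}(1-f,1,\dots,1)\,Q$ with $P,Q\in\mathrm{GL}_n(\mathbb Z_r)$. By Proposition 4.1(a), $1-f$ is $t-\rho$ times a unit of $\mathbb R_r$. Division by $t-\rho$ has norm at most $1/(r-\rho)$ on series vanishing at $\rho$. So, after conjugation by $Q$, the subgroup $H$ is given by
$$V_{i0}\in(1-f)\mathbb R_r\quad(i\neq0),\qquad V_{00}(\rho)>0.$$
It follows that for $V\in H$,
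$$MVM^{-1}\in G,\qquad\|MVM^{-1}-I\|=O(\|V-I\|).\tag{7}$$
Call a matrix *integral* if its entries lie in $\mathbb Z_r$. If $V\in H$ is integral, so is $MVM^{-1}$, because $M$ is invertible over $\mathbb Z[[t]]$.

*Rounding.* Every element of $G$ in a fixed small ball about $I$ lies within $O(r^L)$ of an integral element of $G$. To see this, round the coefficients of every entry except $V_{00}$, and solve $\det V=1$ for $V_{00}$. The cofactor is near $1$, so it is a unit of $\mathbb Z_r$. The same holds for $H$: conjugate by $Q$, and round $V_{i0}/(1-f)$ in place of $V_{i0}$.

Say that $V'$ is *$\eta$-close* to $V$ if $\|V^{-1}V'-I\|<\eta$. Fix $\eta$ so small that the matrices below which are $O(\eta)$-close to $I$ lie in the rounding ball and, if integral, in $\mathcal U$. Then take $L$ with $r^L\ll\eta$.

The elements of $G$ that are $\eta$-close to an integral element of $G$ form a nonempty open set. An element of its closure is $3\eta$-close to an integral element. Translating and rounding shows that it belongs to the set. By connectedness, the set is all of $G$. The same argument applies to $H$. This has two consequences.

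(i) *Every integral $V\in H$ is a product of integral elements of $H$ that are $O(\eta)$-close to $I$.*

Subdivide finely a path from $I$ to $V$ in $H$, and replace the interior division points by nearby integral elements.

(ii) *If integral elements $Z_1,\dots,Z_m\in G$ are $O(\eta)$-close to $I$ and have product $I$, then $\hat Z_1\cdots\hat Z_m\in\Xi$.*

Join consecutive partial products by the arcs $Z_1\cdots Z_{i-1}\cdot Z_i(st)$, $0\le s\le 1$. Each arc stays $O(\eta)$-close to its initial point. The resulting closed curve bounds a disc in $G$. Triangulate the disc so that the partial products are vertices and the vertices of each triangle are $\eta$-close.

Replace each interior vertex by a nearby integral element, and each boundary vertex by the last partial product at or before it. Label an edge from $Z$ to $Z'$ by $\widehat{Z^{-1}Z'}$. Modulo $\Xi$, reversing an edge inverts its label, and the product around each triangle is trivial. So the product around the boundary is trivial modulo $\Xi$. This proves (ii).

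*Conclusion.* Let $(U,V)$ be as in the statement. By Lemma 5.2, both components are products of generators $x_{ij}(y)$ with $y\in t^L\mathbb Z_r$. Splitting each $y$ into finitely many signed monomials and a tail, we may assume $\|y\|<\eta$.

The matrix of $V$ lies in $H$. Write it as $V_1\cdots V_m$ by (i), and put $U_k=MV_kM^{-1}$. By (7) and (ii),
$$(U,V)\equiv\prod_k(\hat U_k,\hat V_k)\pmod{\Xi^2}.$$
Every factor is a realized loop at $M$. ∎

## 7. Proof of Theorem A for mixing shifts

Suppose $\omega(\theta)=0$, and let $g:M_X\to M_Y$ be a polynomial equivalence inducing $\theta$. Both matrices are good. Propositions 4.1(c) and 5.4 give a realized equivalence $\gamma:M_X\to M_Y$ with $\omega(\gamma)=0$.

Let $\zeta_X,\zeta_Y$ be positive null vectors of $M_X(\rho),M_Y(\rho)$. The functionals $x\mapsto x(\rho)\zeta_X$ and $x\mapsto x(\rho)\zeta_Y$ are positive on the dimension modules. Since $\theta$ preserves order, the second component of $g$ carries $\zeta_X$ to a positive multiple of $\zeta_Y$. The second component of any equivalence from Proposition 5.4 preserves the hub coordinate of column vectors. So $\gamma^{-1}g$ is oriented, and so are the realized loops supplied by Proposition 4.1(d).

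Choose $L\ge N$ as in Proposition 6.1. By (2), $\delta(\gamma^{-1}g)\in\Pi_{2L}$. After composing $\gamma$ with loops from Proposition 4.1(d), we may assume that $\delta(\gamma^{-1}g)$ lies in $K_2(\mathbb Z)\subset K_2(T_{2L})$.

Since $p$ is a unit in $T_{2L}$, every element of $\mathrm{St}_n(T_{2L})$ lifts to a product $U$ of generators $x_{ij}(py)$ with $y\in\mathbb Z[t]$. The matrix of $U$ has the form $I+pZ$. Hence
$$V=M_X^{-1}UM_X=I+\operatorname{adj}(M_X)\,Z\,M_X\in\mathrm{SL}_n(\mathbb Z[t]).$$
By (K2), we obtain a polynomial loop $h=(U,V)$ at $M_X$. It is oriented and induces the identity on the cokernel.

Choose $U$ so that the first component of $\gamma^{-1}gh$ is trivial modulo $t^{2L}$. By Lemma 3.4(b), after multiplying $V$ by $\{-1,-1\}$ if necessary, $\delta(\gamma^{-1}gh)=1$ over $T_{2L}$. The second component is then trivial in $\mathrm{St}(T_{2L})$, and hence in $\mathrm{St}_n(T_{2L})$ by (K3).

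By Proposition 6.1, $\gamma^{-1}gh$ is realized. Therefore so is the polynomial equivalence $gh$. Apply the definition to constant sequences. The matrices $M_X,M_Y$ have models with no forbidden words, namely the given graphs. We obtain a conjugacy $X\to Y$ inducing $\theta$. ∎

## 8. Proof of Theorem A in general

We recall the standard structure of $D(X_A)$. It has the Riesz decomposition property. If $d$ is a common multiple of the periods of the components of $A$, its order ideals come from the vertex sets closed under successors for $A^d$. So there are finitely many. Each simple subquotient is either $\mathbb Z$, or has a homomorphism $\tau$ onto a dense subgroup of $\mathbb R$ such that $x>0$ exactly when $\tau(x)>0$.

Let $H$ be such a group and $\alpha$ an order automorphism. For $x_0,z\ge0$, a *slide* replaces $x_0+\alpha z$ by $x_0+z$, with *flux* $z$, or does the reverse, with flux $-z$. Slides preserve the $\alpha$-invariant order ideal generated by an element.

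**Lemma 8.1.** *Suppose $x,x'\ge0$ generate the same $\alpha$-invariant order ideal, $y$ lies in that ideal, and $x'-x=(1-\alpha)y$. Then some sequence of slides of total flux $y$ takes $x$ to $x'$.*

*Proof.* We may assume that this ideal is $H\ne0$.

Suppose first that $H$ is simple. If $H=\mathbb Z$, then $\alpha=1$ and $x=x'\ge1$, so slides of flux $\pm1$ suffice. Otherwise $\tau\alpha$ is a positive multiple of $\tau$. For large $m$ choose $0=y_0,\dots,y_m=y$, with $\tau(y_k)$ very close to $k\tau(y)/m$ and consecutive values distinct. The numbers $\tau(x+(1-\alpha)y_k)$ stay above $\frac12\min(\tau x,\tau x')$. Each $y_k-y_{k-1}$ is positive or negative and has small $\tau$. So these differences are the fluxes of successive slides.

Suppose next that $H$ has no proper nonzero invariant ideal. Then $H=S\oplus\alpha S\oplus\dots\oplus\alpha^{m-1}S$ with $S$ simple and $\alpha^mS=S$. Slide $x$ and $x'$ into $S$, adjusting $y$. The equation then forces $y=(1+\alpha+\dots+\alpha^{m-1})y_0$ with $y_0\in S$. Apply the simple case to $(S,\alpha^m)$, and write each $\alpha^m$-slide as $m$ slides for $\alpha$.

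In general, induct on the number of invariant ideals. Let $J$ be a minimal nonzero one. Slides in $H/J$ lift by Riesz decomposition, so we may assume $y\in J$. Then $x'-x\in J$, and Riesz decomposition gives
$$x=z+x_0,\qquad x'=z+x_0',\qquad z\ge0,\quad x_0,x_0'\in J^+.$$
If $z$ dominates a nonzero element of $J^+$, transfer that element from $z$ to both $x_0$ and $x_0'$. Otherwise $x_0,x_0'$ are already nonzero, since each of $x,x'$ dominates a nonzero element of $J^+$. Apply the previous case to $x_0,x_0'$ in $J$. ∎

We now prove sufficiency in Theorem A. By §7, all the $\theta_Z$ are induced by conjugacies, the case of a point being trivial. We show by induction on the number of irreducible components that $\theta$ is then induced by a conjugacy.

If there is one component, extend the conjugacy on one piece $Z$ equivariantly. It induces $\theta$ because $D(Z)$ generates the module.

Otherwise choose a proper nonzero $t$-invariant order ideal and its image under $\theta$. They give block forms
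$$A=\begin{pmatrix}A_1&E\\0&A_2\end{pmatrix},\qquad B=\begin{pmatrix}B_1&E'\\0&B_2\end{pmatrix}.$$
By induction, the maps that $\theta$ induces on the quotient and on the ideal come from conjugacies. An elementary equivalence $A_1=RS$ or $A_2=RS$ extends to $A$ through
$$A=\begin{pmatrix}R&E\\0&A_2\end{pmatrix}\begin{pmatrix}S&0\\0&I\end{pmatrix}\qquad\text{or}\qquad A=\begin{pmatrix}I&0\\0&R\end{pmatrix}\begin{pmatrix}A_1&E\\0&S\end{pmatrix}.$$
So we may assume that $A_i=B_i$ and that both induced maps are powers of $t$. Up to a power of $t$, the map $\theta$ is then given by an integer matrix $T$ with $AT=TB$, of the form
$$T=\begin{pmatrix}A_1^k&W\\0&A_2^l\end{pmatrix}=\begin{pmatrix}I&0\\0&A_2^l\end{pmatrix}\begin{pmatrix}I&W\\0&I\end{pmatrix}\begin{pmatrix}A_1^k&0\\0&I\end{pmatrix}.$$
The outer factors come from elementary equivalences, which replace $E$ by $EA_2^l$ and $E'$ by $A_1^kE'$. So we may assume
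$$T=\begin{pmatrix}I&W\\0&I\end{pmatrix},\qquad E'-E=A_1W-WA_2.$$
The same equivalences allow us to apply the map $Z\mapsto A_1ZA_2$ to $E,E',W$ simultaneously.

Let $H$ be the ordered direct limit of the integer matrices under this map. It is the dimension group of a nonnegative matrix. Left multiplication by $A_1$ and right multiplication by $A_2$ are commuting order automorphisms of $H$. Define $\alpha$ by $\alpha(A_1Z)=ZA_2$, and put $y=A_1W$. Then $E'-E=(1-\alpha)y$.

Since $\theta$ and $\theta^{-1}$ are positive, $A^kT\ge0$ and $T^{-1}A^k\ge0$ for large $k$. Their upper right blocks give
$$-y\le\sum_{i<k}\alpha^iE,\qquad\alpha^ky\le\sum_{i<k}\alpha^iE\qquad\text{in }H.$$
So $y$ lies in the invariant ideal generated by $E$. By symmetry it lies in that generated by $E'$, and hence these ideals coincide. Lemma 8.1 gives slides from $E$ to $E'$ with total flux $y$.

These slides involve finitely many equations and inequalities, which all hold at some finite stage of the limit. At that stage they are steps $E_0+ZA_2\leftrightarrow E_0+A_1Z$ with matrices $E_0,Z\ge0$, and the signed sum of the matrices $Z$ is $W$. Each step is the elementary equivalence with
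$$R=\begin{pmatrix}I&Z\\0&I\end{pmatrix},\qquad S=\begin{pmatrix}A_1&E_0\\0&A_2\end{pmatrix}.$$
Their composite induces $T$. This proves Theorem A. ∎

## 9. Proof of Theorem B

Let $d$ be a common multiple of the periods of all components of $A$ and $B$. We first reduce positivity to finitely many signs.

**Lemma 9.1.** *Let $\theta:D(X_A)\to D(X_B)$ be a module isomorphism that maps the order ideals bijectively onto the order ideals and is an order isomorphism on each simple subquotient. Then $\theta$ is an order isomorphism.*

*Proof.* Pass to $d$th powers, so that all irreducible blocks are primitive. Let $x\ge0$ be an integer row vector, and let $y$ represent $\theta x$. By symmetry it suffices to show that $yB^k\ge0$ for large $k$. It is enough to check the coordinates in each primitive block $Q$. The remaining coordinates are eventually nonnegative combinations of these at boundedly earlier times.

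If $Q$ lies outside the image of the ideal generated by $x$, these coordinates eventually vanish. Otherwise pass to corresponding subquotients in which $x$ is an order unit and every vertex of $B$ leads to $Q$.

Let $\lambda$ be the spectral radius. It is the only eigenvalue of modulus $\lambda$, so $xA^k=k^e\lambda^k(z+o(1))$ for some $e\ge0$ and some nonzero eigenvector $z\ge0$. Hence $yB^k$ has the same asymptotic form, with a positive multiple of $\theta z$ in place of $z$.

By the Frobenius–Victory theorem [Sc], $z$ is a nonnegative combination of nonnegative eigenvectors $z_P$. Here $P$ ranges over the blocks of radius $\lambda$ from which all other accessible blocks have smaller radius. Up to a positive scalar, $z_P$ is the unique $\lambda$-eigenvector in the real span of the ideal generated by $P$ that is positive in its top simple quotient. The map $\theta$ preserves this description, so $\theta z\ge0$.

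The support of a nonnegative eigenvector is closed under successors. Hence $\theta z$ is strictly positive on $Q$, and so is $yB^k$ for large $k$. ∎

We use the algorithms of Grunewald and Segal [GS] in the following form. One can decide whether two finite tuples of integer matrices are simultaneously conjugate in $\mathrm{GL}_k(\mathbb Z)$, and compute generators for the centralizer of a tuple in $\mathrm{GL}_k(\mathbb Z)$. So one can test lattices over a $\mathbb Z$-order for isomorphism and compute generators of their automorphism groups.

Let $\mathcal E_0$ be an explicitly given ring, free of finite rank over $\mathbb Z$, with a central non-zero-divisor $x$. Let $J_0$ be its intersection with the radical of $\mathcal E_0\otimes\mathbb Q$. Put
$$\mathcal E=\mathcal E_0[1/x],\qquad\bar{\mathcal E}_0=\mathcal E_0/J_0,\qquad\bar{\mathcal E}=\bar{\mathcal E}_0[1/x].$$
Let $\mathcal L$ be the set of finitely generated right $\bar{\mathcal E}_0$-submodules $L\subset\bar{\mathcal E}$ with $L[1/x]=\bar{\mathcal E}$.

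**Lemma 9.2.** *One can compute finitely many representatives of all isomorphism classes in $\mathcal L$. Given $m$, one can compute a finite subset of $\mathcal E^\times$ that generates every abelian quotient of $\mathcal E^\times$ of exponent dividing $m$.*

*Proof.* Join $L$ to $L'$ when $xL\subset L'\subset x^{-1}L$. This graph is locally finite, with computable neighbours. It is connected: pass through $L+L'$, and for $L'\subset L$ use the lattices $L'+x^iL$.

The group $\bar{\mathcal E}^\times$ acts by left multiplication. Its orbits are the isomorphism classes, and its stabilizers are the automorphism groups. By the Jordan–Zassenhaus theorem there are finitely many orbits.

Starting from $\bar{\mathcal E}_0$, examine the neighbours of the representatives found so far until no new class appears. By connectedness this finds every class. Generators of the stabilizers of the representatives, together with elements carrying their neighbours to representatives, generate $\bar{\mathcal E}^\times$. They lift to units of $\mathcal E$, since $J=J_0[1/x]$ is nilpotent.

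It remains to treat $1+J$, which is filtered with quotients $J^i/J^{i+1}$. The finite module $J_0^i/mJ_0^i$ maps onto its localization $J^i/mJ^i$. So it suffices to add the units $1+y$, with $y$ running through $\mathbb Z$-bases of the nonzero powers $J_0^i$, $i\ge1$. ∎

**The algorithm.** Let $L_A$ be $\mathbb Z^n$ modulo the eventual kernel of $A$, and define $L_B$ likewise. With $x=t^{-d}$, we have $D(X_A)=L_A[1/x]$ and $D(X_B)=L_B[1/x]$. Compute the two finite lattices of order ideals. For each isomorphism $\beta$ between them that preserves the ranks of the ideals, do the following.

*1. Compute the homomorphisms.* Let $\mathcal H$ consist of the module homomorphisms $\theta$ with $\theta(I)\subset\beta(I)$ for all order ideals $I$. Let $\mathcal E$ be the ring of endomorphisms of $D(X_A)$ preserving every order ideal. Then $\mathcal H=\mathcal H_0[1/x]$ and $\mathcal E=\mathcal E_0[1/x]$, where $\mathcal H_0$ and $\mathcal E_0$ consist of the maps carrying $L_A$ into $L_B$ and $L_A$ respectively. Both are computed by linear algebra.

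Order ideals are pure subgroups, so a bijective $\theta\in\mathcal H$ satisfies $\theta(I)=\beta(I)$. If such a $\theta$ exists, then $\mathcal H=\theta\mathcal E$, and the bijective elements form the set $\theta\mathcal E^\times$.

*2. Find a bijective element, if there is one.* Let $\bar{\mathcal H}_0$ be $\mathcal H_0/\mathcal H_0J_0$ modulo torsion. Test it for isomorphism with the representatives from Lemma 9.2. An isomorphism extends to $\bar{\mathcal H}_0[1/x]\cong\bar{\mathcal E}$. Let $\theta_0\in\mathcal H$ lift the element corresponding to $1$.

If a bijective $\theta$ exists, this test succeeds and $\theta_0=\theta u$ with $u$ a unit modulo $J$. Then $\theta_0$ is bijective. So we discard $\beta$ if the test fails or $\theta_0$ is not bijective. Bijectivity is decidable: after multiplying $\theta_0$ into $\mathcal H_0$ by a power of $x$, it means that $L_B/\theta_0L_A$ is finite and $x$ is nilpotent on it.

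*3. Test the obstruction.* For bijective $\theta$, each $\theta_Z$ multiplies the Perron functional by a nonzero real number. It preserves order exactly when that number is positive. Record these signs and the obstructions as
$$\chi(\theta)\in\prod_Z\big(\mathbb Z/2\times\Omega(Z)\big),$$
with $\Omega(Z)=0$ when $Z$ is a point. Then $\chi(\theta_0u)=\chi(\theta_0)+\chi(u)$ for $u\in\mathcal E^\times$.

The map $\chi$ is computable. The signs are signs of real algebraic numbers. The equivalence of Lemma 3.4(a) can be written in elementary generators by search. The action of $M$ on a Steinberg word is conjugation by a lift of $M\oplus M^{-1}$, with the second block on unused indices. So §3 produces an explicit Steinberg word representing an element of $K_2(T_N)$. Enumerate consequences of the Steinberg relations until this word is shown equal to one of the finitely many normal forms in Lemma 3.1.

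Lemma 9.2 now computes the finite group $\chi(\mathcal E^\times)$. Test whether it contains $\chi(\theta_0)$.

By Theorem A and Lemma 9.1, $X_A$ and $X_B$ are conjugate exactly when this last test succeeds for some $\beta$. This proves Theorem B. ∎
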